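\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand*\norm[1]{\left\| #1 \right\|}
\newcommand*\Z{\mathbb{Z}}
\newcommand*\R{\mathbb{R}}
\newcommand*\C{\mathbb{C}}
\newcommand*\T{\mathbb{T}}
\newcommand*\D{\mathbb{D}}
\newcommand*\cF{\mathcal{F}}
\newcommand*\cU{\mathcal{U}}
\newcommand*\cK{\mathcal{K}}
\newcommand*\eps{\varepsilon}
\newcommand\set[1]{\left\{ #1 \right\}}

\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\theoremstyle{plain}
\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylemma}[mythm]{Lemma}
\newtheorem{mycor}[mythm]{Corollary}
\newtheorem{myprop}[mythm]{Proposition}

\title[Weak-H\"older continuity with every exponent below one]{Weak-H\"older continuity with every exponent below one for the Lyapunov exponent and integrated density of states of multi-frequency Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

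\begin{document}

\begin{abstract}
For analytic quasiperiodic Schr\"odinger operators with $d\geq2$ frequencies and positive Lyapunov exponent, the Lyapunov exponent and the integrated density of states are known to have modulus of continuity $\exp(-|\ln\delta|^\gamma)$, with an exponent $\gamma$ that deteriorates with $d$ and with the Diophantine class. We show that every $\gamma<1$ is allowed, for every $d$, every Diophantine frequency and every trigonometric polynomial potential, and also for generic analytic potentials. The underlying result is a large deviation estimate with bound $\exp(-N^{1-\eps})$. It is proved by showing that resonant sets contain no algebraic arcs, and then counting resonances by the determinant method.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the modulus of continuity of the Lyapunov exponent of a quasiperiodic cocycle with several frequencies. For $\rho>0$, let $C_\rho$ be the space of $\Z^d$-periodic $M(2,\C)$-valued functions which are holomorphic in $\set{z\in\C^d:|\Im z|<\rho}$ and continuous on its closure, with the supremum norm $\norm{\cdot}_\rho$. For $A\in C_\rho$ and $\omega\in\T^d=\R^d/\Z^d$, put
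$$A_N(z)=A(z+(N-1)\omega)\cdots A(z+\omega)A(z),$$
$$L_N(A,\omega)=\frac1N\int_{\T^d}\ln\norm{A_N(x)}dx,\qquad L(A,\omega)=\lim_{N\to\infty}L_N(A,\omega).$$
Throughout, $\omega$ is a fixed Diophantine vector: for some $\tau,\sigma>0$,
\begin{equation}\label{eq:DC}
\norm{k\cdot\omega}\geq\tau|k|^{-\sigma}\qquad\text{for all }k\in\Z^d\setminus\set0.
\end{equation}

The main examples come from the Schr\"odinger operators
$$(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+V(x+n\omega)\psi(n)$$
on $\ell^2(\Z)$, with $V$ real. Their transfer matrices are the iterates of
$$A^{E,V}(z)=\begin{pmatrix}E-V(z)&-1\\1&0\end{pmatrix}.$$
We write $L(E)=L(A^{E,V},\omega)$. The integrated density of states (IDS) $\mathcal N$ is tied to it by the Thouless formula $L(E)=\int\ln|E-E'|\,d\mathcal N(E')$.

For $d=1$, analytic $V$ and strongly Diophantine $\omega$, Goldstein and Schlag \cite{GS1} proved that $L$ and $\mathcal N$ are H\"older continuous where $L>0$. For $d\geq2$ they obtained only the modulus $\exp(-|\ln\delta|^\gamma)$, called $\gamma$-weak-H\"older, with a small $\gamma=\gamma(d,\sigma)$. Duarte and Klein \cite{DK} extended this to general analytic cocycles, and Liu \cite{Liu} gave explicit exponents at large coupling. Powell \cite{P2} proved a pointwise estimate of the same form jointly in the cocycle and the frequency, with no condition on the perturbed frequency. In all of these works $\gamma$ is inherited from a large deviation estimate. The exceptional set at scale $N$ has measure $e^{-cN}$ when $d=1$, but only the bound $e^{-N^\gamma}$ is available when $d\geq2$ \cite{BG,GS1}.

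There is a concrete obstacle. The phases at which a short transfer matrix is abnormally small form a thin semi-algebraic set, and one has to bound the number of resonances, that is, of visits of $x+j\omega$, $j\leq N$, to this set. For almost every $\omega$, Liu, Powell, Tang, Wang, Zhang and Zhou \cite{LPT} bound this number by $N^{(d-1)/d+\eps}$. They also show that a hyperplane can be visited $N^{(d-1)/(d+1)-\eps}$ times. So no argument using only the measure and the degree of the set can give a small exponent. We show that the sets which actually arise from trigonometric polynomial potentials are visited at most $N^\eps$ times (Theorem \ref{Thm:Count}).

Call a trigonometric polynomial $V=\sum\hat V_ke^{2\pi ik\cdot x}$ \emph{spanning} if $\{k:\hat V_k\neq0\}$ spans $\R^d$. Our main results are the next two theorems.

\begin{mythm}\label{Thm:Main}
Let $\omega$ satisfy \eqref{eq:DC}, let $V$ be a real spanning trigonometric polynomial, and let $E\in\R$ satisfy $L(E)>0$. For every $0<\gamma<1$ and $\rho>0$ there are a neighborhood $\cU$ of $A^{E,V}$ in $C_\rho$ and $C<\infty$ such that
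\begin{equation}\label{eq:Main}
|L(B,\omega)-L(B',\omega')|\leq C\exp\left(-|\ln\delta|^\gamma\right)
\end{equation}
whenever $B,B'\in\cU$, $\omega'\in\T^d$ and $\norm{B-B'}_\rho+\norm{\omega-\omega'}\leq\delta<1$.
\end{mythm}

\begin{mythm}\label{Thm:LDT}
There is $a=a(d,\sigma)>0$ with the following property. Let $\omega,V,E,\rho$ be as in Theorem \ref{Thm:Main} and let $\eps>0$. Then there are a neighborhood $\cU$ of $A^{E,V}$ in $C_\rho$ and $N_0$ such that
\begin{equation}\label{eq:LDT}
\left|\set{x\in\T^d:\left|\tfrac1N\ln\norm{B_N(x)}-L_N(B,\omega)\right|>\kappa}\right|\leq\exp\left(-\kappa N^{1-\eps}\right)
\end{equation}
for all $B\in\cU$, $N\geq N_0$ and $\kappa\geq N^{-a/2}$.
\end{mythm}

Some comments on these statements are in order.

\begin{Remark}
There is no largeness assumption on $V$, and no Diophantine frequency or energy with $L(E)>0$ is removed. For instance, by Herman's bound \cite{H} the theorems apply at every energy to $V=2\lambda\sum_{j\leq d}\cos2\pi x_j$ with $\lambda>1$.
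\end{Remark}

\begin{Remark}\label{Rem:Span}
The spanning condition only matters for uniformity in $B$. Any non-constant trigonometric polynomial can be written as $V(x)=W(Mx)$, where $M$ is an integer $d'\times d$ matrix of rank $d'$ and $W$ is spanning. The vector $M\omega$ is Diophantine, and $x\mapsto Mx$ preserves Haar measure. So for \emph{every} real trigonometric polynomial, \eqref{eq:LDT} holds for $B=A^{E',V}$ with $E'$ in a complex neighborhood of $E$. So does \eqref{eq:Main}, with arbitrary nearby $B'$ and $\omega'$, since its proof uses \eqref{eq:LDT} only for $B$.
\end{Remark}

\begin{Remark}
A function on an interval with modulus \eqref{eq:Main} for some $\gamma>1$ is constant, so only the endpoint $\gamma=1$ is missing. We do not prove H\"older continuity. Our constants come from a compactness argument and are not effective.
\end{Remark}

Three corollaries follow. In each of them $\omega$ is any vector satisfying \eqref{eq:DC}.

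\begin{mycor}\label{Cor:IDS}
Let $V$ be a real trigonometric polynomial, and let $L>0$ on a compact interval $I$. For every $0<\gamma<1$ and all distinct $E,E'\in I$,
$$|L(E)-L(E')|+|\mathcal N(E)-\mathcal N(E')|\leq C_\gamma\exp\left(-\big|\ln|E-E'|\big|^\gamma\right).$$
\end{mycor}

\begin{mycor}\label{Cor:Generic}
For each $\rho>0$, the conclusions of Theorems \ref{Thm:Main} and \ref{Thm:LDT} and of Corollary \ref{Cor:IDS} hold, at all energies with $L(E)>0$, for a residual set of real potentials in the $\norm{\cdot}_\rho$ topology.
\end{mycor}

\begin{mycor}\label{Cor:Dyn}
Let $V$ be a real trigonometric polynomial with $L>0$ on $\R$. For all $p,\eps>0$ and all large $t$,
$$\sup_{x\in\T^d}\sum_{j\in\Z}|j|^p|\langle\delta_j,e^{-itH_x}\delta_0\rangle|^2\leq(\ln t)^{p+\eps}.$$
\end{mycor}

The corresponding bound in \cite{LPT}, which covers analytic potentials and long-range hopping at large coupling, is $(\ln t)^{pd+\eps}$ for almost every $\omega$. The exponent $p$ is sharp already for one frequency \cite{LW}.

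We do not know whether Theorem \ref{Thm:Main} holds for every analytic potential. It is false for general analytic $M(2,\C)$ cocycles, the setting of \cite{P2}, where $\gamma$ must tend to zero as $d$ grows.

\begin{myprop}\label{Prop:Example}
Let $d\geq3$. For almost every $\omega$ there is an entire $M(2,\R)$ cocycle $B$, with distinct finite Lyapunov exponents, at which \eqref{eq:Main} fails for every $\gamma>3/(d+1)$, even with $\omega'=\omega$.
\end{myprop}

Our proof has the shape of the Pila--Zannier strategy in Diophantine geometry \cite{PZ}. By the determinant method of Bombieri--Pila and Pila--Wilkie \cite{BP,PW}, many resonances force an algebraic arc into the resonant set. A transcendence argument then rules such arcs out. In spectral theory, the closest precedent known to us is due to Bourgain and Kachkovskiy \cite{BK}, who count orbit points in thin sets containing no long line segments. The principle that few resonances give a sharper Cartan estimate appears in Goldstein, Schlag and Voda \cite{GSV}, where resonances are controlled by removing frequencies. The main new step here is the transcendence argument.

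Section \ref{Sec:Prelim} collects standard tools. In Section \ref{Sec:Discs} we show that a large deviation estimate along a piece of a complex curve spreads along the curve. In Section \ref{Sec:Arcs} we establish such an estimate near infinity on an algebraic curve, carry it back to the real torus, and exclude algebraic arcs. Section \ref{Sec:Count} counts resonances, Section \ref{Sec:Cont} proves the theorems and corollaries, and Section \ref{Sec:Example} proves Proposition \ref{Prop:Example}.

\section{Preliminaries: Cartan's estimate, large deviations, and Avalanche Principle}\label{Sec:Prelim}

The letters $C$ and $c$ stand for positive constants which may change from line to line and never depend on scales or phases. We write $e(t)=e^{2\pi it}$, and $D(s,r)$ for a disc in $\C$, with $\D=D(0,1)$. A \emph{dyadic} number is a power of two. We first state the known results that we use.

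\begin{mylemma}[Cartan's estimate, {\cite[Lecture 11]{Le}}]\label{Lem:Cartan}
Let $v$ be subharmonic on $D(s_*,2r)$ with $v\leq v(s_*)+\kappa$. For $t>0$, the set $\set{s\in D(s_*,r):v(s)\leq v(s_*)-t}$ is covered by discs whose radii sum to at most $Cre^{-ct/\kappa}$.
\end{mylemma}

Suppose now that $x_*\in\R^d$, and that $v$ is plurisubharmonic with $v\leq v(x_*)+\kappa$ on the complex ball $|z-x_*|<2r$. Applying the lemma on lines through $x_*$ and using polar coordinates gives
\begin{equation}\label{eq:Cartan}
\left|\set{x\in\R^d:|x-x_*|<r,\ v(x)\leq v(x_*)-t}\right|\leq Cr^de^{-ct/\kappa}.
\end{equation}

\begin{mylemma}[{\cite[Section 9]{GS1}, \cite[Chapter 6]{DK}}]\label{Lem:OldLDT}
There is $a=a(d,\sigma)\in(0,1/2)$ such that the following holds. Let $u$ be periodic and plurisubharmonic on $|\Im z|<\varrho$, with $0\leq u\leq K$ and $|u(z+\omega)-u(z)|\leq2K/n$. If $n\geq n_0(K,\varrho,\omega)$, then $|u(x)-\int_{\T^d}u|\leq n^{-a}$ outside a set of $x\in\T^d$ of measure at most $e^{-n^a}$.
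\end{mylemma}

\begin{mylemma}[Avalanche Principle, \cite{GS1,GS2}]\label{Lem:AP}
Let $M_1,\dots,M_k\in SL(2,\C)$, and put $g_j=\ln\norm{M_{j+1}}+\ln\norm{M_j}-\ln\norm{M_{j+1}M_j}$. If $\mu>k$ is large, $\norm{M_j}\geq\mu$ and $g_j<\frac12\ln\mu$ for all $j$, then
$$\ln\norm{M_k\cdots M_1}=\sum_{j\leq k}\ln\norm{M_j}-\sum_{j<k}g_j+O(k/\mu).$$
\end{mylemma}

\begin{mylemma}[\cite{B}; {\cite[main theorem and Lemma 7.1]{P1}}]\label{Lem:Bourgain}
The map $B\mapsto L(B,\omega)$ is continuous on $SL(2,\C)$ cocycles in $C_\rho$. Moreover, for $B$ in a bounded set of such cocycles, if $\norm{k\cdot\omega'}>\delta_0$ for $0<|k|\leq K_0$ and $N>K_0^2/\delta_0$, then $|L_N(B,\omega')-L(B,\omega')|\leq CK_0^{-c}$.
\end{mylemma}

A semi-algebraic set has \emph{complexity} at most $\beta\geq2$ if it is defined by polynomials whose degrees sum to at most $\beta$. In a fixed dimension, its projections and its boundary then have complexity at most $\beta^C$. It has at most $\beta^C$ connected components, and they are path connected \cite{BPR}.

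We will need estimates which stay uniform far from the real torus, where the cocycle is very large. For an $SL(2,\C)$ cocycle $A$, write
$$U_n(z)=\ln\norm{A_n(z)}\geq0,\qquad G_n(z)=U_n(z)+U_n(z+n\omega)-U_{2n}(z)\geq0.$$
For $y\in\R^d$, let $L_n[y]$ and $L[y]$ be the exponents of the cocycle $A(\cdot+iy)$. A family $\cF$ of pairs $(A,\Lambda)$, with $\Lambda\geq1$, is called \emph{admissible} if there are $\varrho,K>0$ and a dyadic $n_1$ such that every pair satisfies:
\begin{enumerate}
\item[(A1)] $A$ is a holomorphic $SL(2,\C)$ cocycle on $|\Im z|<4\varrho\Lambda$, and $\ln\norm A\leq K\Lambda$ there;
\item[(A2)] $L[y]\geq\Lambda/K$ and $L_{n_1}[y]\leq1.01L[y]$ for $|y|\leq\varrho\Lambda$.
\end{enumerate}
Until the end of Section \ref{Sec:Discs}, $(A,\Lambda)$ belongs to such a family. Constants, and the meaning of ``large'', depend on $\cF$ but not on the pair.

\begin{mylemma}\label{Lem:Basic}
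There is $b=b(d,\sigma)$ such that, under \emph{(A1)} alone, the following hold for large $n$.
\begin{enumerate}
\item[(a)] $L_n[y]$ and $L[y]$ are convex and $C$-Lipschitz on $|y|\leq2\varrho\Lambda$.
\item[(b)] If $|y|\leq2\varrho\Lambda$, then $|U_n(x+iy)-nL_n[y]|\leq\Lambda n^{1-a}$ outside a set of $x\in\T^d$ of measure at most $e^{-n^a}$.
\item[(c)] If $|\Im z|\leq\varrho\Lambda$, then $U_n(z)\leq nL_n[\Im z]+C_0\Lambda n^{1-a}$.
\item[(d)] If $|\Im z|\leq\varrho\Lambda$ and $J\geq n^b$, then
$$\frac1J\sum_{j=0}^{J-1}U_n(z+jn\omega)\geq nL_n[\Im z]-C\Lambda n^{1-a}.$$
\end{enumerate}
\end{mylemma}

\begin{proof}
The torus average of a plurisubharmonic function is convex in $y$, and $0\leq L_n\leq K\Lambda$. This gives (a). Part (b) is Lemma \ref{Lem:OldLDT} for $u=U_n(\cdot+iy)/(n\Lambda)$. For (c), use the sub-mean value inequality on the ball of radius $\varrho n^{-a}$ about $z$, and apply (a) and (b) on each horizontal slice.

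For (d), let $y=\Im z$. The squared Hilbert--Schmidt norm of $A_n(x+iy)$ extends holomorphically to $|\Im x|<2\varrho\Lambda$ with bound $4e^{2K\Lambda n}$. So on $\T^d$ it is within $1/2$ of a real trigonometric polynomial $P$ of degree at most $Cn$. Let
$$\Theta=\set{x:P(x)\leq\exp(2nL_n[y]-4\Lambda n^{1-a})}.$$
By (b), $|\Theta|\leq e^{-n^a}$. Off $\Theta$ we have $U_n(x+iy)\geq nL_n[y]-3\Lambda n^{1-a}$.

In the variables $\cos2\pi x_i,\sin2\pi x_i$, the set $\Theta$ is semi-algebraic of complexity $Cn$. Thicken it by $t$ in each coordinate direction in turn. Each intermediate set meets every coordinate circle in at most $n^{C(d)}$ arcs, so each step adds at most $n^{C(d)}t$ to the measure. Hence $\Theta$ is covered by $n^{C(d)}$ grid cubes of total measure at most $1/n$. By \eqref{eq:DC} and the Erd\H os--Tur\'an--Koksma inequality, $(x+jn\omega)_{j<J}$ has discrepancy at most $C(n^\sigma/J)^{c(d,\sigma)}$. So for suitable $b$, at most $2J/n$ of these points lie in $\Theta$. Since $U_n\geq0$, (d) follows.
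\end{proof}

Define the \emph{resonant sets}
$$S_n(\lambda)=\set{z:U_n(z)\leq\lambda nL[\Im z]},\qquad \hat S_n(\lambda)=S_n(\lambda)\cup S_{2n}(\lambda),$$
and abbreviate $S_n=S_n(0.95)$.

\begin{mylemma}\label{Lem:Chain}
Let $n$ be large and dyadic, $k\leq e^{\sqrt n}$ and $|\Im z|\leq\varrho\Lambda$. Suppose that $z+jn\omega\notin\hat S_n(0.9)$ for $0\leq j<k$. Then
\begin{equation}\label{eq:Chain}
U_{kn}(z)=\sum_{j=0}^{k-1}U_n(z+jn\omega)-\sum_{j=0}^{k-2}G_n(z+jn\omega)+O(1)\geq\tfrac12knL[\Im z],
\end{equation}
and for $0<l<k$,
\begin{equation}\label{eq:Junction}
U_{ln}(z)+U_{(k-l)n}(z+ln\omega)-U_{kn}(z)\leq C\Lambda n.
\end{equation}
\end{mylemma}

\begin{proof}
Write $L=L[\Im z]$. By (A2), subadditivity and Lemma \ref{Lem:Basic}(c), $U_n\leq1.02nL$ along the orbit. Thus $G_n(z+jn\omega)\leq0.24nL$, and Lemma \ref{Lem:AP} with $\mu=e^{0.9nL}$ gives \eqref{eq:Chain}. Now apply \eqref{eq:Chain} to the three terms in \eqref{eq:Junction}. Up to $O(1)$, everything cancels except one value of $G_n$.
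\end{proof}

\section{Resonant sets along analytic discs: propagation in scale and in radius}\label{Sec:Discs}

Lemma \ref{Lem:Basic}(b) says nothing about a given curve, which could lie entirely in $S_n$. In this section we show that if a piece of a complex curve mostly avoids the resonant sets over one long range of scales, then it does so at all larger scales, and eventually the rest of the curve does too. The second statement is similar in spirit to the quasi-analyticity theorems of Beurling and Gonchar for functions with fast rational approximation, although we do not use them.

An \emph{$m$-disc} is an analytic curve $\Gamma\subset\D\times\C^d$ whose projection to $\D$ is a branched covering with at most $m$ sheets. We regard its fibers $\Gamma_s$ as subsets of $\C^d$, counted with multiplicity. We require all fibers to lie in one ball of radius $\varrho\Lambda$ with real center. A $1$-disc is just a holomorphic map from $\D$ to such a ball.

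If $u$ is continuous and plurisubharmonic, then $\sum_{z\in\Gamma_s}u(z)$ is subharmonic in $s$. After centering and dividing by $\Lambda$, each coordinate of $z\in\Gamma_s$ is a root of a monic polynomial of degree at most $m$ with bounded holomorphic coefficients. Consequently, over any fixed compact subset of $\D$,
\begin{equation}\label{eq:Holder}
\begin{gathered}
\text{if $s$ moves along a path of diameter $t$, then any continuous}\\
\text{choice of $z\in\Gamma_s$ moves by at most $C\Lambda t^{1/m}$.}
\end{gathered}
\end{equation}
For $x\in\R^d$ and $0<r<1$, put
$$Z_n(x,r)=\set{|s|\leq r:(x+\Gamma_s)\cap S_n\neq\emptyset},\qquad p_n(r)=\sup_{x}\operatorname{area}Z_n(x,r).$$
All scales in this section are dyadic. Set $Q=12m+8$ and $c_0=1/(b+2)$.

\begin{mylemma}\label{Lem:Step}
Fix $\cF$, $m$ and $0<r_0\leq r_1<1$. There are $N_0$ and $c_1>0$ such that the following holds for every $m$-disc. Suppose that $N\geq N_0$, $r\in[r_0,r_1]$, and
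\begin{equation}\label{eq:Hyp}
p_\ell(r)\leq(\ln\ell)^{-Q}\qquad\text{for }N^{c_0}\leq\ell\leq N/2.
\end{equation}
Then:
\begin{enumerate}
\item[(i)] for every $x$, the set $Z_N(x,r)$ is covered by discs whose radii sum to at most $e^{-\ln^2N}$;
\item[(ii)] if $m=1$, then $p_N(r+c_1/\ln\ln N)\leq(\ln N)^{-Q}$.
\end{enumerate}
\end{mylemma}

\begin{proof}
Fix $x$, and define
$$v(s)=\sum_{z\in\Gamma_s}\frac{U_N(x+z)}{\Lambda N},\qquad w(s)=\sum_{z\in\Gamma_s}\left(\frac{L_N[\Im z]}\Lambda+C_0N^{-a}\right).$$
By Lemma \ref{Lem:Basic}(c), $v\leq w$ term by term. By (A2) and $L_N\geq L$,
\begin{equation}\label{eq:Gap}
w(s)-v(s)\geq1/(20K)\qquad\text{whenever }(x+\Gamma_s)\cap S_N\neq\emptyset.
\end{equation}

We first show that $w-v$ is small on average. Let $n$ be the largest dyadic number with $n^{b+1}\leq N$. Repeated bisection gives the identity
\begin{equation}\label{eq:Bisect}
U_N(z)=\sum_{0\leq j<N/n}U_n(z+jn\omega)-\sum_{n\leq\ell\leq N/2}\ \sum_{0\leq j<N/2\ell}G_\ell(z+2j\ell\omega).
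\end{equation}
By Lemma \ref{Lem:Basic}(d) and $L_n\geq L_N$, the first sum is at least $NL_N[\Im z]-C\Lambda Nn^{-a}$.

For the second sum, let $k$ be dyadic and comparable to $(\ln N)^{Q/2}$. For $n\leq\ell\leq N/2$, the scales $\ell/k$ and $2\ell/k$ lie in the range of \eqref{eq:Hyp}. Fix $x'\in\R^d$. Outside a set of $s$ of area $Ck(\ln N)^{-Q}\leq C/k$, Lemma \ref{Lem:Chain} applies at every point of $x'+\Gamma_s$, with $2k$ blocks of length $\ell/k$. There \eqref{eq:Junction} gives $G_\ell\leq C\Lambda\ell/k$. Since $G_\ell\leq2K\Lambda\ell$ everywhere,
$$\int_{|s|\leq r}\sum_{z\in\Gamma_s}G_\ell(x'+z)\leq C\Lambda\ell/k.$$
There are $O(\ln N)$ values of $\ell$ in \eqref{eq:Bisect}, so
\begin{equation}\label{eq:Mean}
\int_{|s|\leq r}(w-v)\leq Cn^{-a}+\frac{C\ln N}k\leq C(\ln N)^{-6m-3}=:\eta.
\end{equation}

Now let $t>0$ be small. Every disc of radius $t$ in $\set{|s|\leq r}$ contains a point where $w-v\leq\eta t^{-2}$. Hence $\set{|s|\leq r+t}$ is covered by $O(t^{-2})$ discs $D(s_*,4t)$ centered at such points. By \eqref{eq:Holder} and Lemma \ref{Lem:Basic}(a), on $D(s_*,8t)$ we have
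$$v\leq w\leq v(s_*)+\kappa,\qquad\kappa:=\eta t^{-2}+Ct^{1/m}.$$
If $\kappa\leq1/(40K)$, then \eqref{eq:Gap} gives $v\leq v(s_*)-1/(40K)$ at the points of $Z_N(x,r+t)$ in this disc. By Lemma \ref{Lem:Cartan}, $Z_N(x,r+t)$ is covered by discs whose radii sum to at most $Ct^{-1}e^{-c/\kappa}$.

For (i), take $t=(\ln N)^{-3m}$, so that $\kappa\leq C(\ln N)^{-3}$. For (ii), take $t=c_1/\ln\ln N$. Then $\kappa\leq Ct$ for large $N$, so $e^{-c/\kappa}\leq(\ln N)^{-c/c_1}$, and we choose $c_1$ small.
\end{proof}

The gain in radius in (ii) is just large enough to be iterated.

\begin{mycor}\label{Cor:Prop}
Under the hypotheses of Lemma \ref{Lem:Step}:
\begin{enumerate}
\item[(a)] conclusion \emph{(i)} holds at every scale $N'\geq N$;
\item[(b)] if $m=1$ and $r'<1$, then $p_\ell(r')\leq e^{-\ln^2\ell}$ for all large $\ell$.
\end{enumerate}
\end{mycor}

\begin{proof}
Conclusion (i) gives $p_N(r)\leq e^{-\ln^2N}\leq(\ln N)^{-Q}$. So \eqref{eq:Hyp} holds for $2N$, and (a) follows by induction.

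For (b), we may assume $r'>r$, and we use the constants of Lemma \ref{Lem:Step} for the interval $[r,r']$. Let $\mathcal P(u,M)$ be the statement that $p_\ell(u)\leq(\ln\ell)^{-Q}$ for all $\ell\geq M$. By (a), $\mathcal P(r,M)$ holds for all large $M$. Suppose that $\mathcal P(u,M)$ holds, with $r\leq u\leq r'$ and $M$ large, and let
$$u^+=\min\big(r',\ u+c_1/\ln\ln(M^{1/c_0^2})\big).$$
By (ii), $p_\ell(u^+)\leq(\ln\ell)^{-Q}$ for $M^{1/c_0}\leq\ell\leq M^{1/c_0^2}$. This gives \eqref{eq:Hyp} at radius $u^+$ for the first dyadic $N\geq M^{1/c_0^2}$. So $\mathcal P(u^+,M^{1/c_0})$ holds, by (a).

When this step is repeated, the $j$-th gain in radius is $c_1/(\ln\ln M+(j+1)\ln(1/c_0))$, until $r'$ is reached. These gains have a divergent sum, so $r'$ is reached in finitely many steps. One more use of (a) finishes the proof.
\end{proof}

\section{Resonant sets contain no algebraic arcs}\label{Sec:Arcs}

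In this section and the next, $A=A^{E,V}$ is as in Theorem \ref{Thm:Main}. An algebraic curve in $\C^d$ goes to infinity, where the potential is large. We will verify \eqref{eq:Hyp} there, and then return to the real torus by Corollary \ref{Cor:Prop}.

Since $A(\bar z)=\overline{A(z)}$, the convex function $L[y]$ is even. Therefore
\begin{equation}\label{eq:Positive}
L[y]\geq L[0]>0\qquad\text{for all }y\in\R^d.
\end{equation}
Also $L_n[y]\to L[y]$ locally uniformly, by convexity. So the single pair $(A,1)$ is admissible for every $\varrho$.

Let $h(y)=\max\{k\cdot y:\hat V_k\neq0\}$. This is a norm on $\R^d$, because $V$ is real and spanning. We have Herman's bound \cite{H},
\begin{equation}\label{eq:Herman}
2\pi h(y)-C\leq L[y]\leq\sup_x\ln\norm{A(x+iy)}\leq2\pi h(y)+C.
\end{equation}
To see the first inequality, choose a vertex $k$ of the convex hull of $\{k:\hat V_k\neq0\}$ with $-k\cdot y=h(y)$. The Fourier coefficient at $nk$ of the upper left entry of $A_n$ has modulus $|\hat V_k|^n$. Hence $\sup_xU_n(x+iy)\geq n(2\pi h(y)+\ln|\hat V_k|)$, and Lemma \ref{Lem:Basic}(c) applies.

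Near infinity, the difficulty is that the leading terms of $V$ may cancel along the curve at some sites. A priori, one such site could make a long stretch of the product collapse. The next lemma excludes this. Its proof uses the normal form for products of elementary matrices which goes back to Nagao and Cohn \cite{Na,Co}.

Let $\mathcal R$ be the ring of real-valued finite sums $f(t)=\sum_{\lambda\in\R}c_\lambda e(\lambda t)$. For $f\neq0$, let $\deg f$ be the largest $\lambda$ with $c_\lambda\neq0$. Degrees add under multiplication. Because $f$ is real, $\deg f>0$ unless $f$ is constant. The degree of a matrix is the largest degree of its non-zero entries.

\begin{mylemma}\label{Lem:Degree}
Let $\theta\in\R^d\setminus\set0$. There is $\ell_0$ such that the matrix $t\mapsto A_\ell(x+t\theta)$ has degree at least $0.99\,h(\theta)\ell$ for all $\ell\geq\ell_0$ and all $x\in\R^d$.
\end{mylemma}

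\begin{proof}
Write $h=h(\theta)$, $\cK=\{k:\hat V_k\neq0,\ k\cdot\theta=h\}$ and $V_\theta(x)=\sum_{k\in\cK}\hat V_ke(k\cdot x)$. Put $f_j(t)=E-V(x+j\omega+t\theta)$. The coefficient of $e(ht)$ in $f_j$ is $-V_\theta(x+j\omega)$. Call the site $j$ \emph{regular} if this coefficient is not zero. Let $\nu$ be the number of irregular sites in $[0,\ell)$. The zero set of $V_\theta$ is closed and has measure zero, so $\nu=o(\ell)$ uniformly in $x$, by unique ergodicity. It is therefore enough to prove that the degree is at least $h(\ell-C\nu)$.

\emph{Reduction.} We have
$$A_\ell(x+t\theta)=T(f_{\ell-1})J\cdots T(f_0)J,\qquad T(f)=\begin{pmatrix}1&f\\0&1\end{pmatrix},\quad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
We bracket this word into consecutive subwords $C_0B_1C_1\cdots B_rC_r$. The \emph{connectors} $C_i$ have values in $SL(2,\R)$. The \emph{letters} $B_i$ have upper triangular values, with constant real diagonal and upper right entry $g_i\in\mathcal R$. At the start the letters are the $T(f_j)$, and $C_0$ is empty. We apply two moves for as long as possible.
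\begin{enumerate}
\item A constant letter is joined with the two adjacent connectors to form one connector.
\item An upper triangular connector lying between two letters is joined with them to form one letter.
\end{enumerate}
Each move lowers the number of letters. At the end, every $g_i$ has positive degree and none of $C_1,\dots,C_{r-1}$ is upper triangular. Let $E_{12}=T(1)-T(0)$. Expanding the product gives the term
$$g_1\cdots g_r\,C_0E_{12}C_1E_{12}\cdots E_{12}C_r$$
and terms of lower degree. The displayed term is not zero, since $E_{12}C_iE_{12}=(C_i)_{21}E_{12}$. So the product has degree $\sum\deg g_i$.

The connector used in a move of type (2) is a subword
$$D_{p,q}=JT(f_{q-1})J\cdots T(f_{p+1})J$$
lying between $T(f_q)$ and $T(f_p)$. We then call $(p,q)$ a \emph{link}. Here $q\geq p+2$, since $J$ is not triangular. A regular site which is not an endpoint of a link is touched by neither move, so it survives as a letter of degree $h$. It remains to show that there are at most $C\nu$ links.

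\emph{Counting links.} When the link $(p,q)$ is created, all the sites of an earlier link $(p',q')$ lie in one subword. So either $p<p'<q'<q$, or $[p',q']$ contains no site strictly between $p$ and $q$. Thus the links form a forest under nesting. A regular site strictly between $p$ and $q$ is an endpoint of a link nested in $(p,q)$.

Different links have different left endpoints and different right endpoints. So at most $2\nu$ links have $p+1$ or $q-1$ irregular. A leaf has $p+1$ irregular. Hence there are at most $\nu$ leaves, and at most $\nu$ links with two or more children. Any other link has a child starting at $p+1$, a child ending at $q-1$, and only one child. That child is $(p+1,q-1)$. It follows that the links are covered by at most $3\nu$ chains of the form
$$(p-j,q+j),\qquad0\leq j\leq j_0.$$

We bound the length of a chain. Suppose that $D_{p,q}=\left(\begin{smallmatrix}\alpha&\beta\\0&1/\alpha\end{smallmatrix}\right)$ is constant. Then
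$$D_{p-1,q+1}=JT(f_q)D_{p,q}T(f_p)J=\begin{pmatrix}-1/\alpha&0\\ \alpha f_p+\beta+f_q/\alpha&-\alpha\end{pmatrix}.$$
If this too is upper triangular, then $f_q+\alpha^2f_p$ is constant, and $\alpha$ has been replaced by $-1/\alpha$. Taking coefficients of $e(ht)$ along the chain, we get
$$V_\theta(x+(q+2i)\omega)+\alpha^2V_\theta(x+(p-2i)\omega)=0\qquad\text{for }0\leq2i<j_0.$$
As a function of the integer $i$, the left side is a non-trivial combination of geometric sequences with ratios $e(\pm2k\cdot\omega)$, $k\in\cK$. These $2|\cK|$ ratios are distinct, by \eqref{eq:DC} and because $\cK\cap(-\cK)=\emptyset$. By the Vandermonde determinant, such a combination cannot vanish at $2|\cK|$ consecutive integers. So $j_0<4|\cK|$, and there are at most $12|\cK|\nu$ links.
\end{proof}

\begin{mylemma}\label{Lem:Curve}
Let $\Gamma\subset\C^d$ be an irreducible algebraic curve through $0$, and let $\phi:X\to\Gamma$ be its normalization. Every point of $X$ has a coordinate neighborhood $O$ such that
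$$\sup_{x\in\R^d}\operatorname{area}\set{\zeta\in O:x+\phi(\zeta)\in S_\ell}\leq Ce^{-\ln^2\ell}\qquad\text{for all dyadic }\ell.$$
\end{mylemma}

\begin{proof}
Let $X_0$ be the open set of points with this property. Take any relatively compact coordinate disc in $X$ which meets $X_0$, and parametrize it by $\D$ so that its center is in $X_0$. Corollary \ref{Cor:Prop}(b), for the pair $(A,1)$ with $\varrho$ large, shows that the whole disc lies in $X_0$. So $X_0$ is also closed. As $X$ is connected, it suffices to show that $X_0\neq\emptyset$.

Parametrize a branch of $\Gamma$ at infinity by a Laurent series
$$\psi(s)=\xi s^\mu+O(|s|^{\mu-1}),\qquad|s|\text{ large},\quad\mu\geq1,\quad\xi\neq0.$$
After rotating $s$, we may assume that $\theta=-\Im\xi\neq0$. Write $h=h(\theta)$. For small fixed $\eta>0$ and large $R$, put $\Lambda=R^\mu$ and $\psi_R(\zeta)=\psi(R+\eta R\zeta)$, $\zeta\in\D$. Then
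\begin{equation}\label{eq:Far}
|\psi_R(\zeta)-\Lambda\xi|\leq C\eta\Lambda.
\end{equation}
By \eqref{eq:Herman}, the pairs $(A(\cdot-i\Lambda\theta),\Lambda)$, with $R$ large, form an admissible family with $\varrho=|\theta|/2$ and $n_1=1$. The map $\psi_R+i\Lambda\theta$ is a $1$-disc for the corresponding pair. We claim that, for each fixed $\ell\geq\ell_0$, this disc satisfies
\begin{equation}\label{eq:Claim}
p_\ell(1/2)\to0\qquad\text{as }R\to\infty.
\end{equation}
Given the claim, fix $N\geq N_0$ with $N^{c_0}\geq\ell_0$, and then take $R$ so large that \eqref{eq:Hyp} holds with $r=1/2$. Corollary \ref{Cor:Prop}(a) then shows that $X_0\neq\emptyset$.

To prove the claim, call $k,k'\in\Z^d$ equivalent if $(k-k')\cdot z$ vanishes on $\Gamma$. In that case $k\cdot\theta=k'\cdot\theta$. Let $F$ be an entry of $A_\ell$. Collecting equivalent Fourier modes, we can write
$$F(x+\psi(s))=\sum_ic_i(x)e(k_i\cdot\psi(s)),\qquad F(x+t\theta)=\sum_ic_i(x)e(tk_i\cdot\theta).$$
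Here the $k_i$ are inequivalent, $|k_i|\leq C\ell$, and the $c_i$ are continuous on $\T^d$. By Lemma \ref{Lem:Degree} and compactness, there is $c(\ell)>0$ such that for every $x$, some entry $F$ and some $i$ satisfy
\begin{equation}\label{eq:BigCoef}
|c_i(x)|\geq c(\ell),\qquad k_i\cdot\theta\geq0.99h\ell.
\end{equation}

Since $0\in\Gamma$, the functions $(k_i-k_j)\cdot z$, $i\neq j$, are non-constant on $\Gamma$. It follows that the functions $e_i=e(k_i\cdot\psi)$ are linearly independent. Indeed, differentiating a shortest linear relation over the function field of $\Gamma$ would show that some $e_i/e_j$ is rational on $\Gamma$. This is impossible, because $(k_i-k_j)\cdot z$ has a pole.

The $j$-th derivative of $e_i$ is $P_{ij}e_i$, with $P_{ij}$ meromorphic at $\infty$. By the Wronskian criterion, the square matrix $(P_{ij})$ has non-zero determinant, so its inverse grows at most polynomially. Together with Cauchy's estimate, this gives, for large $|s|$ and uniformly in $x$,
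\begin{equation}\label{eq:Wronski}
|c_i(x)e(k_i\cdot\psi(s))|\leq|s|^{C(\ell)}\sup_{|s'-s|\leq1}|F(x+\psi(s'))|.
\end{equation}

Now take any sequence $R\to\infty$ and any phases $x_R$. The subharmonic functions $v_R(\zeta)=U_\ell(x_R+\psi_R(\zeta))/(2\pi\ell\Lambda)$ are uniformly bounded. Along a subsequence they converge in $L^1_{loc}(\D)$ to a subharmonic function $v$. By \eqref{eq:Far}, \eqref{eq:BigCoef} and \eqref{eq:Wronski}, every $\zeta\in\D$ is the limit of points $\zeta_R$ with $v_R(\zeta_R)\geq0.99h-C\eta-o(1)$, where $C$ does not depend on $\ell$. By Hartogs' lemma, $v\geq0.98h$ on $\D$ if $\eta$ was chosen small. On the other hand, \eqref{eq:Herman} and \eqref{eq:Far} give $v_R(\zeta)\leq0.96h$ whenever $x_R+\psi_R(\zeta)\in S_\ell$ and $R$ is large. So the area of such $\zeta$ in $|\zeta|\leq1/2$ tends to zero. This proves \eqref{eq:Claim}.
\end{proof}

Because \eqref{eq:Hyp} involves only finitely many scales, compactness makes this result uniform in the curve and in the cocycle. By the continuity statement in Lemma \ref{Lem:Bourgain}, the pairs $(B,1)$, with $B$ an $SL(2,\C)$ cocycle close to $A$ in $C_\rho$, form an admissible family $\cF_0$ for some small $\varrho$. For the rest of this section and in the next, neighborhoods of $A$ are taken within this family, and $U_n$, $S_n$ refer to $B$. Algebraic curves are complex and may be reducible.

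\begin{mythm}\label{Thm:NoArcs}
For all $D,\alpha\geq1$ there are a neighborhood $\cU$ of $A$ and $n_0$ with the following property. If $B\in\cU$ and $n\geq n_0$ is dyadic, then every path in $\hat S_n(0.95)\cap\R^d$ which lies on an algebraic curve of degree at most $D$ has diameter less than $n^{-\alpha}$.
\end{mythm}

\begin{proof}
Suppose not. After passing to subpaths and translating, we find cocycles $B^{(i)}\to A$, scales $n_i\to\infty$, points $x_i\in\R^d$, curves $\Gamma^{(i)}$ of degree at most $D$, and paths $\ell_i\subset\Gamma^{(i)}$ from $0$ of diameter $n_i^{-\alpha}$, such that $x_i+\ell_i$ lies in the set $\hat S_{n_i}(0.95)$ of $B^{(i)}$.

Projective curves of bounded degree form a compact family \cite{Ch}. So we may assume that the projective closures of the $\Gamma^{(i)}$ converge in the Hausdorff metric to a projective curve. Let $\Gamma$ be its affine part, so that $0\in\Gamma$. Choose linear coordinates $(z_1,z')$ such that $z_1$ is non-constant on each component of $\Gamma$ through $0$. Then choose a polydisc $\Delta\times\Delta'$ about $0$, inside the ball of radius $\varrho$, whose closure meets no other component and for which $\Gamma$ misses $\overline\Delta\times\partial\Delta'$. For large $i$, the curve $\Gamma^{(i)}$ also misses $\overline\Delta\times\partial\Delta'$. After rescaling $\Delta$ to $\D$, the parts of $\Gamma$ and $\Gamma^{(i)}$ in the polydisc are $D$-discs. Let $p_\ell$ and $p_\ell^{(i)}$ be the corresponding quantities for $A$ and $B^{(i)}$.

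Apply Lemma \ref{Lem:Curve} to each component of $\Gamma$ through $0$. Finitely many of the resulting neighborhoods cover the part over $|s|\leq1/2$, and we may take $s$ to be Lipschitz on each. Hence $p_\ell(1/2)\leq Ce^{-\ln^2\ell}$. We also have, for each fixed $\ell$,
$$\limsup_{i\to\infty}p^{(i)}_\ell(1/2)\leq p_\ell(1/2).$$
To see this, choose phases which nearly realize the suprema, and pass to a subsequence along which they converge modulo $\Z^d$ to some $x$. If $s$ lies in the $i$-th exceptional set for infinitely many $i$, then $s\in Z_\ell(x,1/2)$, by the Hausdorff convergence and the continuity of $U_\ell$ and $L$. The reverse Fatou lemma gives the inequality.

Therefore, for one large $N$ and all large $i$, the disc $\Gamma^{(i)}$ satisfies \eqref{eq:Hyp} with $r=1/2$, $m=D$ and $\cF=\cF_0$. Apply Corollary \ref{Cor:Prop}(a) at the scales $n_i$ and $2n_i$. The projection of $\ell_i$ to $\D$ is connected, so it has diameter at most $4e^{-\ln^2n_i}$. By \eqref{eq:Holder}, $n_i^{-\alpha}\leq Ce^{-(\ln^2n_i)/D}$. This is false for large $i$.
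\end{proof}

\section{Counting resonances}\label{Sec:Count}

We now convert the absence of arcs into a bound on orbit points. The first lemma is the standard determinant argument of \cite{BP,PW}, with room for a small error.

\begin{mylemma}\label{Lem:Det}
Given $\mu\geq2$ and $\eps>0$, there are $D_1,\alpha_1,C$ such that the following holds. Let $H\geq2$, and let $Y\subset[-H,H]^\mu$ be semi-algebraic, of dimension less than $\mu$ and complexity at most $\beta$. Then the integer points within $H^{-\alpha_1}$ of $Y$ lie on at most $C\beta^CH^\eps$ algebraic hypersurfaces of degree at most $D_1$.
\end{mylemma}

\begin{proof}
Let $M$ be the number of monomials of degree at most $D_1$ in $\mu$ variables. Let $w$ be the sum of the degrees of the $M$ lowest monomials in $\mu-1$ variables. Then $M\geq cD_1^\mu$ and $w\geq cM^{\mu/(\mu-1)}$. So we can fix $D_1$ with $MD_1/w\leq\eps/\mu$.

We use the Yomdin--Gromov lemma in the form of \cite[Theorem 1]{BN}. It covers $Y/H$ by the images of at most $C\beta^C$ maps $(0,1)^{\mu-1}\to\R^\mu$ with $C^M$ norm at most $C$. Cut the domain of each map into cubes of side at most $t=cH^{-\eps/\mu}$. This gives at most $C\beta^CH^\eps$ pieces.

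Take $M$ points of $H^{-1}\Z^\mu$ within $H^{-\alpha_1-1}$ of one piece, and form the determinant of the $M$ monomials at these points. Moving the points onto the piece changes it by $O(H^{-\alpha_1})$. For points on the piece, Taylor expansion in the chart bounds it by $Ct^w$, since no Taylor monomial can be used twice in a non-zero term of the expansion. For small $c$ and large $\alpha_1$, the original determinant is therefore less than $H^{-MD_1}$ in modulus. It lies in $H^{-j}\Z$ for some $j\leq MD_1$, so it is zero. Thus one non-zero polynomial of degree at most $D_1$ vanishes at all the points near this piece.
\end{proof}

\begin{mylemma}\label{Lem:Orbit}
For every $\eps>0$ there are $D,\alpha,C$, depending only on $\eps$ and $\omega$, such that the following holds. Let $N\geq2$, and let $X\subset[0,1]^d$ be semi-algebraic of complexity at most $\beta$. Suppose that every path in $X$ which lies on an algebraic curve of degree at most $D$ has diameter less than $N^{-\alpha}$. Then for every $x$,
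$$\#\set{0\leq j\leq N:x+j\omega\in X+\Z^d}\leq C\beta^CN^\eps.$$
\end{mylemma}

\begin{proof}
We may assume that $\beta\leq N$ and $x,\omega\in[0,1]^d$. Put $\pi(j,p)=x+j\omega-p$, and
$$\tilde X=\set{(j,p)\in[0,N]\times\R^d:\pi(j,p)\in X}\subset[-2N,2N]^{d+1}.$$
We prove the following statement by induction on $\mu$. For all $D_0$ and $\eps$ there are $D,\alpha,C$ such that, under the hypothesis of the lemma, every irreducible variety $W\subset\C^{d+1}$ of dimension $\mu$ and degree at most $D_0$ contains at most $C\beta^CN^\eps$ integer points of $\tilde X$. The case $W=\C^{d+1}$ is the lemma. If $j$ is constant on $W$, there are at most $2^d$ points. So we assume it is not.

Let $\mu=1$. Then $\pi(W)$ lies on a curve of degree at most $D_0$. The set $W\cap\tilde X$ has at most $\beta^C$ components. If $D\geq D_0$, the image of each under $\pi$ has diameter at most $N^{-\alpha}$. By \eqref{eq:DC}, distinct integer points of $\tilde X$ have images at least $cN^{-\sigma}$ apart. For large $\alpha$, each component therefore contains at most one integer point.

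Let $\mu\geq2$. Choose $\mu$ coordinates, the first of which is $j$, that are algebraically independent on $W$. Let $\varphi:W\to\C^\mu$ be the projection onto them. Each remaining coordinate satisfies a polynomial equation over these, of degree at most $D_0$. Let $P_0$ be the product of the leading coefficients of these equations. Then $P_0\neq0$, and $\varphi$ has finite fibers over $\set{P_0\neq0}$. The set
$$Y=\varphi(W\cap\tilde X)\cap\set{P_0\neq0}\subset\R^\mu$$
has complexity at most $\beta^C$.

Consider a line in $\R^\mu$ parallel to the last axis. The part of $W$ lying over it and over $\set{P_0\neq0}$ is contained in a curve of degree at most $D_0$, by B\'ezout's theorem. This curve can be taken in a hyperplane $j=\text{const}$, on which $\pi$ is an affine isometry. By the hypothesis, $Y$ meets the line in at most $\beta^C$ intervals of length at most $N^{-\alpha}$. Hence every point of $Y$ is within $N^{C-\alpha}$ of the boundary $\partial Y$, which has dimension less than $\mu$.

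For large $\alpha$, Lemma \ref{Lem:Det} puts the integer points of $Y$ on at most $C\beta^CN^{\eps/2}$ hypersurfaces of bounded degree. We add $\set{P_0=0}$ to this list. Since the chosen coordinates are algebraically independent, each hypersurface cuts $W$ in boundedly many irreducible varieties of dimension $\mu-1$ and bounded degree. The induction hypothesis, with $\eps/2$ in place of $\eps$, completes the proof.
\end{proof}

\begin{mythm}\label{Thm:Count}
Let $\eps>0$, and let $\eps'>0$ be small enough in terms of $\eps$ and $\omega$. There are a neighborhood $\cU$ of $A$ and $N_0$ such that the following holds. If $B\in\cU$, $N\geq N_0$, and $n$ is the dyadic number in $[N^{\eps'},2N^{\eps'})$, then for every $x\in\T^d$,
$$\#\set{0\leq j\leq N:x+j\omega\in\hat S_n(0.92)}\leq N^\eps.$$
\end{mythm}

\begin{proof}
Let $\ell\in\set{n,2n}$. By truncating Fourier and then Taylor series, we approximate the squared Hilbert--Schmidt norm of $B_\ell$ on $[0,1]^d$, within $1/2$, by a real polynomial $P_\ell$ of degree at most $n^2$. Let $X\subset[0,1]^d$ be the union of the two sets $\{P_\ell\leq e^{1.87\ell L(B,\omega)}\}$. For large $n$ it has complexity at most $n^3$, and
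$$\hat S_n(0.92)\cap[0,1]^d\subset X\subset\hat S_n(0.95).$$
Take $D,\alpha,C$ from Lemma \ref{Lem:Orbit} for $\eps/2$. Theorem \ref{Thm:NoArcs}, with exponent $\alpha/\eps'$, verifies the hypothesis of that lemma. The count is then at most $Cn^{3C}N^{\eps/2}$. This is at most $N^\eps$ if $3C\eps'<\eps/2$ and $N$ is large.
\end{proof}

\section{Large deviations and weak-H\"older continuity of the Lyapunov exponent}\label{Sec:Cont}

Any $B\in C_\rho$ close to $A$ can be written as $B=e^{\chi}\tilde B$, with $\chi=\frac12\ln\det B$ and $\det\tilde B=1$. Both factors are Lipschitz in $B$. The scalar factor adds $\int\Re\chi$ to the Lyapunov exponent at every frequency. By \eqref{eq:DC}, the Birkhoff sums of $\chi-\int\chi$ over $\omega$ are uniformly bounded. So it is enough to prove both theorems for $SL(2,\C)$ cocycles.

\begin{proof}[Proof of Theorem \ref{Thm:LDT}]
We may assume $\eps<1/10$. Let $n$ be as in Theorem \ref{Thm:Count}, and let $n'$ be the first dyadic number with $n'\geq n^{2/a}$. We take $\eps'$ so small that $n'\leq N^\eps$. Rounding $N$ down to a multiple of $n'$ changes $U_N$ by $O(n')$, so we may assume that $n'$ divides $N$.

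Fix $x_0\in\R^d$ and put $r=e^{-C_1n}$, with $C_1$ large. Divide $[0,N)$ into intervals of length $n'$. Call one of them \emph{bad} if it contains some $j$ with $x_0+j\omega\in\hat S_n(0.92)$. At most $N^\eps$ are bad. The bad intervals and the maximal runs of the others partition $[0,N)$ into at most $3N^\eps$ intervals $I$. Write $U_I(z)=U_{|I|}(z+(\min I)\omega)$ and $\Sigma=\sum_IU_I(x_0)$.

On a complex ball of radius $5r$ with real center, $U_n$, $U_{2n}$ and $L[\Im z]$ vary by at most $e^{-n}$. So Lemma \ref{Lem:Chain} applies to each run $I$ throughout the ball $|z-x_0|<5r$, and \eqref{eq:Chain} gives $U_I(z)=U_I(x_0)+O(1)$. For a bad interval, $U_I=O(n')$. Hence
\begin{equation}\label{eq:Upper}
U_N(z)\leq\sum_IU_I(z)=\Sigma+O(N^{2\eps})\qquad\text{for }|z-x_0|<5r.
\end{equation}

By Lemma \ref{Lem:Basic}(b), all real $x_*$ outside a set of measure $3Ne^{-n^2}$ satisfy
$$U_N(x_*)\geq NL_N(B,\omega)-N^{1-a},\qquad x_*+jn'\omega\notin\hat S_{n'}(0.9)\quad(0\leq j<N/n').$$
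This measure is much less than $r^d$, so we can choose such an $x_*$ with $|x_*-x_0|<r$. Apply \eqref{eq:Junction} at scale $n'$ at each division point of the partition. This gives
$$U_N(x_*)\geq\sum_IU_I(x_*)-Cn'N^\eps\geq\Sigma-CN^{2\eps}.$$
With \eqref{eq:Upper}, we conclude that $U_N\leq U_N(x_*)+CN^{2\eps}$ on $|z-x_*|<4r$. Now \eqref{eq:Cartan}, with $t=\kappa N/2\geq N^{1-a}$, gives
$$\left|\set{|x-x_0|<r:U_N(x)<NL_N(B,\omega)-\kappa N}\right|\leq Cr^d\exp(-c\kappa N^{1-2\eps}).$$
We sum this over $O(r^{-d})$ balls covering $\T^d$. By Lemma \ref{Lem:Basic}(c), there are no upward deviations of size $\kappa\geq N^{-a/2}$. This proves \eqref{eq:LDT} with $3\eps$ in place of $\eps$.
\end{proof}

The passage from large deviations to continuity follows \cite{GS1}, and \cite{P2} for the perturbation of the frequency.

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
We may assume that $\delta$ is small. Fix $\gamma<\gamma'<1$. Let $U_\ell$ and $U'_\ell$ refer to $(B,\omega)$ and $(B',\omega')$, and use primes in the same way for the exponents. Let $n$ be dyadic and comparable to $c_2|\ln\delta|$. For small $c_2$, telescoping gives
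\begin{equation}\label{eq:Finite}
\sup_{\T^d}|U_\ell-U'_\ell|\leq e^{Cn}\delta\leq\delta^{1/2}\qquad(\ell=n,2n).
\end{equation}
By Theorem \ref{Thm:LDT} for $B$ and by (A2), we have $0.95\ell L\leq U'_\ell\leq1.03\ell L$ for $\ell=n,2n$, outside a set of measure $e^{-n^{\gamma'}}$.

Let $k=\lfloor\exp(n^{\gamma'}/2)\rfloor$. Outside a set of measure $1/k$, Lemma \ref{Lem:AP} applies to $k$ consecutive blocks of $(B',\omega')$ of length $n$. Integrating over $\T^d$ gives
$$|L'_{kn}+L'_n-2L'_{2n}|\leq C/k.$$
Put $K_0=k^{1/(\sigma+3)}$. Since $k\delta\to0$, we have $\norm{j\cdot\omega'}>\frac\tau2K_0^{-\sigma}$ for $0<|j|\leq K_0$. So Lemma \ref{Lem:Bourgain} gives $|L'_{kn}-L'|\leq Ck^{-c}$. Therefore
$$|L'+L'_n-2L'_{2n}|\leq C\exp(-cn^{\gamma'}).$$
The same bound holds for $(B,\omega)$. Subtracting and using \eqref{eq:Finite}, we obtain $|L-L'|\leq C\exp(-c|\ln\delta|^{\gamma'})$. This implies \eqref{eq:Main}.
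\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:IDS}]
By Remark \ref{Rem:Span} and compactness, $L$ has the stated modulus in a complex neighborhood of $I$. The bound for $\mathcal N$ follows from the Thouless formula, which gives
$$L(E+i\delta)-L(E)\geq\tfrac12\ln2\cdot\big(\mathcal N(E+\delta)-\mathcal N(E-\delta)\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Generic}]
For $j\geq2$, let $\mathcal W_j\subset C_\rho$ be the open set of cocycles having a neighborhood on which \eqref{eq:Main} and \eqref{eq:LDT} hold with $1-\gamma=\eps=1/j$. Let $\mathcal O_j$ be the set of real $V$ such that $A^{E,V}\in\mathcal W_j$ whenever $|E|\leq j$ and $L(E)\geq1/j$. This set is open, by the continuity of $L$ and the compactness of $[-j,j]$. It is dense, because it contains all spanning trigonometric polynomials. Every $V\in\bigcap_j\mathcal O_j$ has the required properties.
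\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Dyn}]
By Remark \ref{Rem:Span}, we may assume that $V$ is spanning. Let $\Phi(j,E)$ be the transfer matrix of $H_x$ from $0$ to $j$, and let $E_0=\norm V_\infty+4$. Damanik and Tcheremchantsev \cite[Theorem 1]{DT} proved that, for $t\geq1$,
$$\sum_{j>N}|\langle\delta_j,e^{-itH_x}\delta_0\rangle|^2\leq Ce^{-cN}+Ct^4\int_{-E_0}^{E_0}\frac{dE}{\max_{0\leq j<N}\norm{\Phi(j,E+i/t)}^2},$$
with constants depending only on $E_0$. The same holds on the left half-line.

By compactness, Theorem \ref{Thm:Count} applies to $A^{E+i/t,V}$ for all $|E|\leq E_0$, once $t$ and $N$ are large. So for every $x$, the interval $[1,N-1]$ contains an interval of length at least $N^{1-2\eps}$ with no resonances. By \eqref{eq:Chain}, the transfer matrix across this interval has norm at least $\exp(cN^{1-2\eps})$. Hence $\norm{\Phi}^2$ is at least this large at one of its endpoints. The left half-line is treated in the same way. Thus
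$$\sum_{|j|>N}|\langle\delta_j,e^{-itH_x}\delta_0\rangle|^2\leq Ct^4\exp(-cN^{1-2\eps}).$$
It follows that the sites $|j|>(\ln t)^{1/(1-3\eps)}$ contribute $O(1)$ to the $p$-th moment. Since $\eps$ is arbitrary, the corollary follows.
\end{proof}

\section{A singular cocycle with many resonances}\label{Sec:Example}

If the determinant may vanish, the resonant set can contain an ellipsoid, and ellipsoids can carry many orbit points.

\begin{proof}[Proof of Proposition \ref{Prop:Example}]
Almost every $\omega$ satisfies \eqref{eq:DC} and $\operatorname{dist}(j\omega,\Z^d)\geq|j|^{-1/d-o(1)}$. Fix such an $\omega$. For a positive definite quadratic form $q$ on $\R^d$, let $M(q,N)$ be the number of integers $|j|\leq N$ such that $|q(j\omega-p)-1|<e^{-N}$ for some $p\in\Z^d$. We claim that, for some $q$,
\begin{equation}\label{eq:Ellipsoid}
M(q,N)\geq N^{\frac{d-2}{d+1}-o(1)}\qquad\text{along a sequence }N\to\infty.
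\end{equation}
For fixed $N$, the function $M(\cdot,N)$ is lower semicontinuous. By Baire's theorem, it suffices to find, for any given form $q_0$, forms $q\to q_0$ and scales $N\to\infty$ satisfying this bound.

By Dirichlet's theorem, there are primitive vectors $(k,l)\in\Z^d\times\Z$ with $|k\cdot\omega-l|=R^{-d}$ and $|k|\leq CR$, for arbitrarily large $R$. The vectors $w=j\omega-p$ with $(j,p)\in\Z^{d+1}$ and $k\cdot p=lj$ form a lattice $\mathcal L\subset\R^d$ of covolume $R^{-d}$. Since $k\cdot w=j(k\cdot\omega-l)$, we have $|j|\leq CR^{d+1}|w|$. By the choice of $\omega$, every non-zero $w\in\mathcal L$ then has length at least $R^{-1-o(1)}$. By Minkowski's second theorem, $\mathcal L$ has a basis of vectors of length $R^{-1+o(1)}$, whose dual basis vectors have length $R^{1+o(1)}$.

Rounding the coefficients of $q_0$ in this basis, we obtain a form $q_1=q_0+o(1)$ with $q_1(\mathcal L)\subset H^{-1}\Z$, where $H=R^{2+o(1)}$. The shell $|q_1-1|\leq1/\ln R$ contains $R^{d-o(1)}$ points of $\mathcal L$. So $q_1$ takes a single value $\lambda=1+o(1)$ at $R^{d-2-o(1)}$ or more of them. Each $j$ accounts for boundedly many of these points. Taking $q=q_1/\lambda$ and $N=\lceil CR^{d+1}\rceil$ proves the claim.

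With $q$ as in \eqref{eq:Ellipsoid}, define
$$f(x)=C_2\prod_{p\in\Z^d}\big(1-e^{1-q(x-p)}\big)^2,\qquad B^\delta=\begin{pmatrix}f&\delta\\ \delta&1\end{pmatrix}.$$
The function $f$ is entire and periodic. On $\R^d$ it is non-negative, and it vanishes on $\set{q=1}$. Choose $C_2$ so that $\int\ln f>0$. Then $B^0$ has Lyapunov exponents $\int\ln f$ and $0$.

Take $N$ from the sequence in \eqref{eq:Ellipsoid}, and put $M=M(q,N)$, $\delta=e^{-N}$ and $r=e^{-C_3N/M}$, with $C_3$ large. For large $N$ we have $r\geq e^{-N}$. So for $|x|<r$,
$$\prod_{|j|\leq N}f(x+j\omega)\leq C^Nr^M\leq e^{-1}\delta^2.$$
All entries of $B^\delta$ are non-negative, so the upper left entry of its products is supermultiplicative. Over any window of length at least two, this entry is at least $\delta^2$, and it is also at least the product of the values of $f$. Hence each window of length $2N+1$ centered at a visit to $\set{|x|<r}$ gains a factor $e$ over the unperturbed product. By the ergodic theorem, a typical orbit contains disjoint windows of this kind with density at least $cr^d/N$. Therefore
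$$L(B^\delta,\omega)-L(B^0,\omega)\geq cr^d/N\geq\exp\left(-|\ln\delta|^{\frac3{d+1}+o(1)}\right).\qedhere$$
\end{proof}

\end{document}
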